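\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CH}{\mathbb{H}_{\mathbb{C}}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\U}{\mathrm{U}}

\begin{document}

\title[Minimum volume cusped complex hyperbolic orbifolds]{Minimum volume cusped complex hyperbolic orbifolds in dimensions three, four and five}
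\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Our main result is:

\begin{figure}[t]
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline\hline
$n$ & volume $v_n$ & Euler characteristic & minimizers & field\\
\hline
3 & $\pi^3/720$ & $-1/1920$ & 1 & $\BQ(\sqrt{-1})$\\
4 & $\pi^4/14580$ & $1/31104$ & 2 & $\BQ(\sqrt{-3})$\\
5 & $\pi^5/4592700$ & $-1/6531840$ & 1 & $\BQ(\sqrt{-3})$\\
\hline\hline
\end{tabular}
\end{center}
\caption{The smallest cusped complex hyperbolic $n$-orbifolds, counted up to isometry. The holomorphic sectional curvature is $-1$.}
\end{figure}

\begin{theorem}\label{main}
Let $n=3$, $4$ or $5$, and let $\Gamma$ be a non-cocompact lattice in $\PU(n,1)$. Then $\Vol(\CH^n/\Gamma)\ge v_n$, where $v_n$ is given in figure 1. Up to isometry, equality holds for exactly one orbifold if $n=3$ or $5$, and for exactly two if $n=4$. All four of these orbifolds are arithmetic.
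\end{theorem}

For $n=3$ and $n=5$ the minimizers are the Deligne--Mostow orbifolds with weights $\frac14(1,1,1,1,1,3)$ and $\frac16(1,1,1,1,1,1,1,5)$, points of equal weight being unordered. The Gauss--Bonnet formula $\Vol=(-4\pi)^n\chi/(n+1)!$ turns the theorem into an analogue of Hurwitz's bound:

\begin{corollary}\label{hurwitz}
Let $M$ be a non-compact complex hyperbolic manifold of finite volume and complex dimension $3$, $4$ or $5$. Then $M$ has at most $1920\,|\chi(M)|$, $31104\,|\chi(M)|$ or $6531840\,|\chi(M)|$ holomorphic automorphisms, respectively. Each bound is attained by infinitely many manifolds.
\end{corollary}

In real hyperbolic geometry the smallest cusped orbifold was found by Meyerhoff (\cite{me}) in dimension three, and the answer is now known up to dimension nine (see Hild, \cite{hi}). Those proofs use sharp or nearly sharp bounds on the density of horoball packings. In the complex case, Hersonsky and Paulin (\cite{hp}), Parker (\cite{pa}) and Hwang (\cite{hw}) obtained lower bounds from cusp neighborhoods, and Adeboye and Wei (\cite{aw}) obtained a lower bound for all orbifolds. None of these bounds identifies a smallest orbifold. Parker conjectured the answer for $n=2$, and Stover (\cite{st}) confirmed it among arithmetic lattices; we do not treat that dimension here.

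For $n\ge3$ the closest work is that of Emery and Stover (\cite{es}), who studied the minimum among \emph{arithmetic} lattices by means of Prasad's formula. Theorem \ref{main} shows that their values for $n=4$ and $5$ are the minima among all lattices. For $n=3$ the formula in the arXiv version of \cite{es} gives $|\chi|=1/6480$, which by Theorem \ref{main} is not attained. That formula is computed for a unitary group which is quasi-split at every finite prime. In signature $(3,1)$ the discriminant is negative, so Hilbert reciprocity rules such a group out. We use \cite{es} only for $n=4$, where this issue does not arise.

The proof follows the strategy that Gabai, Meyerhoff and Milley (\cite{gmm}), building on Cao and Meyerhoff (\cite{cm}), used for hyperbolic $3$-manifolds. They record the distances between lifts of a maximal cusp in a \emph{Euclidean spectrum}, and study triples of horoballs. Either the horoballs are spread out, in which case the cusp can be inflated to capture a large volume, or they are so crowded that a small configuration closes up. In the second case the manifold is a Dehn filling of one on a short list.

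Here the same alternative takes the following form. An inequality for triples allows us to inflate the cusp. If the resulting volume is at most $v_n$, then the cusp has one of five shapes. For each of these shapes, two tangent horoballs and their neighbors can avoid overlapping in only one way. The translations fixing the two horoballs then generate a specific subgroup $\Gamma_0$, which plays the part of the Mom structure of \cite{gmm}. No Dehn filling is needed at the end, because $\Gamma_0$ is already a lattice. All the estimates can be checked by hand.

Section 2 sets up notation and defines a \emph{full pair} of horoballs. Section 3 contains the lemmas on pairs, triples and quadrilaterals of horoballs. In Section 4 we inflate the cusp, and in Section 5 we list the cusp shapes which survive. Section 6 shows that each of these determines $\Gamma_0$, and Section 7 shows that $\Gamma_0$ has finite covolume. Theorem \ref{main} and Corollary \ref{hurwitz} are deduced in Section 8.

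\section{Definition of a full pair}

Put $m=n-1$. Let $h$ be the standard Hermitian form on $\BC^m$, linear in the first variable, and write $h(\zeta)=h(\zeta,\zeta)$ and $E=\im h$. Give $\BC\oplus\BC^m\oplus\BC$ the form
\[
\langle(a,\zeta,b),(a',\zeta',b')\rangle=a\bar b'+b\bar a'-\tfrac12h(\zeta,\zeta').
\]
The points of $\CH^n$ are the positive lines. Each is spanned by a unique vector
\[
X=\left(u+\tfrac14h(\zeta)+it,\ \zeta,\ 1\right),\qquad u>0.
\]
We write $X=(y,u)$, where $y=(\zeta,t)$ lies in $\mH=\BC^m\times\BR$. The volume form is $u^{-n-1}\,du\,dt\,d\zeta$. Setting $u=0$ gives a null vector $Y$ for each $y\in\mH$, and we define
\[
z(y,y')=\langle Y,Y'\rangle=\tfrac14h(\zeta-\zeta')+i\left(t-t'-\tfrac12E(\zeta,\zeta')\right).
\]
The one remaining null line is spanned by $p_\infty=(1,0,0)$.

The \emph{translations} fixing $p_\infty$ are the maps
\[
T(v,\tau):(a,\zeta,b)\mapsto\left(a+\tfrac12h(\zeta,v)+(\tfrac14h(v)+i\tau)b,\ \zeta+bv,\ b\right).
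\]
They act simply transitively on $\mH$, preserve $z$, and satisfy
\begin{equation}\label{law}
T(v,\tau)T(v',\tau')=T\left(v+v',\ \tau+\tau'+\tfrac12E(v',v)\right).
\end{equation}
Those with $v=0$ are called \emph{vertical}. The \emph{rotations} $\U(m)$ act on the middle coordinate.

From now on $\Gamma$ is a lattice in $\PU(n,1)$ with a cusp at $p_\infty$. It may have other cusps. Let $\Gamma_\infty$ be the stabilizer of this cusp and let $N$ be its subgroup of translations. By Auslander's theorem (\cite{au}), $N$ acts cocompactly on $\mH$, and $F=\Gamma_\infty/N$ is a finite subgroup of $\U(m)$. After conjugating by a dilation, the vertical translations in $N$ are generated by $T(0,1)$. The vectors $v$ which occur in $N$ form an $F$-invariant lattice $\Lambda\subset\BC^m$, and each $v\in\Lambda$ determines a class $\tau(v)\in\BR/\BZ$.

By (\ref{law}), $E$ is integral on $\Lambda$. The covolume $d$ of $\Lambda$ is the absolute value of the Pfaffian of $E$, so it is a positive integer. We set
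\[
R=|F|/d,
\]
so that $\mH/\Gamma_\infty$ has volume $1/R$.

Let $\mB$ be the $\Gamma$-orbit of $p_\infty$. Its elements are null vectors, defined up to scalars of modulus one, and we refer to them as \emph{horoballs}. For distinct $p,q\in\mB$ let $e(p,q)=|\langle p,q\rangle|$. As in \cite{gmm}, we call the set of these numbers the \emph{Euclidean spectrum}. For $p\ne p_\infty$ we write $c_p=e(p,p_\infty)$, and we let $y_p=(\zeta_p,t_p)\in\mH$ be the \emph{center} of $p$, that is, the point which $p$ represents. The \emph{height} of $X=(y,u)$ relative to $p$ is
\begin{equation}\label{height}
u_p(X)=\frac{\langle X,X\rangle}{2|\langle X,p\rangle|^2}=\frac{u}{c_p^2\,|u+z(y,y_p)|^2},
\end{equation}
and its height relative to $p_\infty$ is $u$. It follows that $u_pu_q\le e(p,q)^{-2}$, with equality on the geodesic from $p$ to $q$.

The maximal cusp neighborhood therefore lifts to the sets $\{u_p\ge1/\lambda\}$, where $\lambda$ is the least element of the Euclidean spectrum. We call $p$ \emph{full-sized} if $c_p=\lambda$.

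Let $\Omega$ be the set of points at which $u>u_p$ for all $p\ne p_\infty$. Almost every point of $\CH^n$ has a unique horoball of greatest height, so
\begin{equation}\label{ford}
\Vol(\CH^n/\Gamma)=\Vol(\Omega/N)/|F|.
\end{equation}

After conjugating by a translation, we may assume that $p_0=(0,0,\lambda)$ belongs to $\mB$. Its center is the origin $0$ of $\mH$. The isometry
\[
\iota(a,\zeta,b)=(b/\lambda,\ \zeta,\ \lambda a)
\]
exchanges $p_\infty$ and $p_0$, so $\iota\Gamma\iota$ satisfies the same normalizations as $\Gamma$. Denote its data by $N'$, $\Lambda'$ and $\tau'$. Since $p_0$ and $p_\infty$ are equivalent under $\Gamma$, the lattice $\Lambda'$ is the image of $\Lambda$ under some rotation.

\begin{definition}
The \emph{group of the pair} $(p_\infty,p_0)$ is the subgroup $\Gamma_0$ of $\Gamma$ generated by $N$ and $\iota N'\iota$. The pair is \emph{full} if for every $y\in\mH$ there is some $\gamma\in N$ with $|z(y,\gamma0)|<1/\lambda$, and the same holds for $N'$.
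\end{definition}

\section{Lemmas on pairs, triples and quadrilaterals}

Restricting two vertical translations to a complex geodesic is the usual way to prove Shimizu's lemma in this setting (see \cite{hp}, \cite{pa}). It also shows that the bottom of the spectrum is discrete.

\begin{lemma}\label{spectrum}
Every element of the Euclidean spectrum is either at least $2$ or equal to $2\cos(\pi/k)$ for an integer $k\ge3$. In particular the only possible values below $\sqrt3$ are $1$, $\sqrt2$ and $\varphi=(1+\sqrt5)/2$.
\end{lemma}

\noindent\emph{Proof:} For $p\in\mB$ the map $T_p(x)=x+i\langle x,p\rangle p$ is conjugate in $\Gamma$ to $T(0,1)$. Let $e=e(p,q)$. The maps $T_p$ and $T_q$ act trivially on the orthogonal complement of $p$ and $q$. In a suitable basis of the span of $p$ and $q$ they have matrices
\[
\begin{bmatrix}1&e\\0&1\end{bmatrix}\quad\text{and}\quad\begin{bmatrix}1&0\\-e&1\end{bmatrix}.
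\]
These generate a discrete group, whose image has index at most two in the group generated by $w\mapsto w+e$ and $w\mapsto-1/w$. By Hecke's theorem (\cite{he}), the latter is discrete only for the stated values of $e$.\qed

\bigskip
The first part of the next lemma is the counterpart of Lemma 3.4 of \cite{gmm}. Put $\rho=|z|+\re z$.

\begin{lemma}\label{triple}
Let $p$, $q$ and $p_\infty$ be distinct horoballs. Then $e(p,q)=c_pc_q|z(y_p,y_q)|$, and for every $y\in\mH$,
\[
|z(y_p,y_q)|\le\rho(y,y_p)+\rho(y,y_q).
\]
\end{lemma}

\begin{corollary}\label{short}
\begin{enumerate}
\item If $v\in\Lambda$ is non-zero and $\tau\in\tau(v)$, then $|\frac14h(v)+i\tau|\ge1/\lambda$. In particular $h(v)^2\ge16\lambda^{-2}-4$, and equality forces $\tau(v)=\frac12$.
\item If $p$ and $q$ are full-sized and $\zeta_p\ne\zeta_q$, then $h(\zeta_p-\zeta_q)^2\ge16\lambda^{-2}-4$.
\item Suppose that $v_1,v_2,v_3\in\Lambda$ have sum zero and the same norm $h(v_j)=h_0>0$, and that $E(v_1,v_2)$ is even. Then $\lambda^{-2}\le h_0^2/16+1/9$.
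\end{enumerate}
\end{corollary}

\noindent\emph{Proof:} The formula for $e(p,q)$ is the definition of $z$. For the inequality, translate $y$ to the origin. Then
\[
z(y_p,y_q)=z(y_p,0)+z(0,y_q)-\tfrac12h(\zeta_p,\zeta_q),
\]
and the last term has modulus at most $\frac14h(\zeta_p)+\frac14h(\zeta_q)=\re z(y_p,0)+\re z(0,y_q)$.

By the formula, distinct full-sized horoballs satisfy $|z(y_p,y_q)|\ge1/\lambda$. Applying a vertical translation to one of them, we can arrange that $|\im z|\le\frac12$. This gives (1) and (2). In (3), equation (\ref{law}) shows that $\tau(v_1)+\tau(v_2)+\tau(v_3)=0$ in $\BR/\BZ$. The three classes therefore cannot all lie in $(\frac13,\frac23)$, and we apply (1) to one which does not.\qed

\bigskip
A neighbor of $p_\infty$ and a neighbor of $p_0$ must either coincide or have disjoint interiors. This gives a constraint which involves both $\Lambda$ and $\Lambda'$.

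\begin{lemma}\label{quad}
Let $v\in\Lambda$, $\tau\in\tau(v)$, $v'\in\Lambda'$ and $\tau'\in\tau'(v')$. Put $z=\frac14h(v)+i\tau$ and $z'=\frac14h(v')+i\tau'$. Then
\[
Q=\left|1+\lambda^2z\bar z'-\tfrac12\lambda h(v,v')\right|
\]
is either zero or at least $1$.
\end{lemma}

\noindent\emph{Proof:} The vectors $T(v,\tau)p_0=\lambda(z,v,1)$ and $\iota T(v',\tau')\iota p_\infty=(1,\lambda v',\lambda^2z')$ lie in $\mB$. Their inner product has modulus $\lambda Q$. This is zero if they are the same horoball, and at least $\lambda$ otherwise.\qed

\section{Bounding the cusp parameters}

The maximal cusp has volume $\lambda^n/(nR)$. In this section we improve on that by lowering the horosphere and removing the parts which leave $\Omega$. The outcome is:

\begin{proposition}\label{bounds}
Suppose that $\Vol(\CH^n/\Gamma)\le v_n$. Then $R>K_n\lambda^n$, where $K_3=11.36$, $K_4=64.6$ and $K_5=6058$. Moreover $R$ is strictly greater than the corresponding entry of the following table.
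\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|ccc}
 & $\lambda=1$ & $\lambda=\sqrt2$ & $\lambda\ge\varphi$\\
\hline
$n=3$ & $12$ & $32$ & $48$\\
$n=4$ & $75$ & $258$ & $442$\\
$n=5$ & $7700$ & $34000$ & $67000$
\end{tabular}
\end{center}
\end{proposition}

Both of our estimates start from the same remark. Suppose that $U$ is a positive $N$-invariant function on $\mH$, that $\Omega$ contains every point $(y,u)$ with $u>U(y)$, and that the mean of $U$ over $\mH/N$ is at most $\overline U$. Integrating $u^{-n-1}$ and applying (\ref{ford}) and Jensen's inequality, we get
\begin{equation}\label{jensen}
\Vol(\CH^n/\Gamma)\ge\frac{1}{nR\,\overline U^{\,n}}.
\end{equation}

\begin{lemma}\label{inflate}
Inequality (\ref{jensen}) holds with
\[
\overline U=\frac{\sqrt3}{2\lambda}\left(1+\frac{3^{-(n+1)/2}}{2n+1}\right).
\]
\end{lemma}

\noindent\emph{Proof:} Let $u_0=\sqrt3/(2\lambda)$. For each horoball $p\ne p_\infty$ with $c_pu_0<1$, write $c_pu_0=\cos\alpha_p$ and $r_p=u_0\tan\alpha_p$. Since $c_p\ge\lambda$, we have $0<\alpha_p\le\pi/6$. Writing $z(y,y_p)=s+i\sigma$, define
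\[
D_p=\{y:\rho(y,y_p)<r_p\}=\{\sigma^2+2r_ps<r_p^2\}.
\]
These sets are pairwise disjoint. Indeed, if $D_p$ met $D_q$, then Lemma \ref{triple} would give
\[
e(p,q)<c_pc_q(r_p+r_q)=\frac{\sin(\alpha_p+\alpha_q)}{u_0}\le\lambda.
\]

Now suppose that $u>u_0$ and $(y,u)\notin\Omega$. By (\ref{height}) there is a horoball $p$ with $(u+s)^2+\sigma^2\le c_p^{-2}$. This forces $c_pu_0<1$, so $c_p^{-2}=u_0^2+r_p^2$. Since $(u+s)^2-u_0^2\ge2u_0(u+s-u_0)$, we find that
\[
u-u_0\le f_p(y),\qquad\text{where}\quad f_p=\max\left(0,\ \frac{r_p^2-\sigma^2-2u_0s}{2u_0}\right).
\]
We may therefore take $U=u_0+\sum_pf_p$.

Recall that $s=\frac14h(\zeta-\zeta_p)$. In the coordinates $(\zeta,\sigma)$, the set where $f_p>0$ is an ellipsoid of dimension $2n-1$. It lies in $D_p$, and takes up the fraction $(r_p/u_0)^{n-1}$ of the volume of $D_p$. The mean of $f_p$ over this ellipsoid is $2/(2n+1)$ times its maximum $r_p^2/(2u_0)$. So the mean of $f_p$ over $D_p$ is $u_0\tan^{n+1}\alpha_p/(2n+1)$. As the sets $D_p$ are disjoint and $\tan\alpha_p\le1/\sqrt3$, the lemma follows.\qed

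\bigskip
When $\lambda=1$, the gap in the Euclidean spectrum gives a better estimate.

\begin{lemma}\label{gap}
If $\lambda=1$, then (\ref{jensen}) holds with $\overline U=1-\frac{n-1}{n}\cdot\frac{\sqrt3}{8}$.
\end{lemma}

\noindent\emph{Proof:} Let $\delta=\sqrt3/8$. Around each point $\zeta_p$ with $p$ full-sized, consider the ball $h(\zeta-\zeta_p)<4\delta$ in $\BC^m$. By Corollary \ref{short}(2), distinct centers satisfy $h(\zeta_p-\zeta_q)\ge2\sqrt3=16\delta$, so these balls are disjoint. Let $U=1-\frac14h(\zeta-\zeta_p)$ on each ball and $U=1-\delta$ elsewhere.

A point outside $\Omega$ satisfies $u\le c_p^{-1}-\frac14h(\zeta-\zeta_p)$ for some $p$. If $p$ is not full-sized, then $c_p^{-1}\le1/\sqrt2<1-\delta$ by Lemma \ref{spectrum}. So $u\le U$ in either case. The mean of $U$ over each ball is $1-\delta(n-1)/n$, and $U$ is smaller than this outside the balls.\qed

\bigskip
\noindent\emph{Proof of Proposition \ref{bounds}:} By (\ref{jensen}) we have $R\ge(nv_n)^{-1}\overline U^{\,-n}$. The factors are as follows, rounded down.
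\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|ccc}
 & $n=3$ & $n=4$ & $n=5$\\
\hline
$(nv_n)^{-1}$ & $7.740$ & $37.41$ & $3001.5$\\
$(\lambda\overline U)^{-n}$ in Lemma \ref{inflate} & $1.468$ & $1.727$ & $2.0185$\\
$\overline U^{\,-n}$ in Lemma \ref{gap} & $1.596$ & $2.031$ & $2.588$
\end{tabular}
\end{center}
The first two rows give $R>K_n\lambda^n$, and with it the columns $\lambda=\sqrt2$ and $\lambda\ge\varphi$. The first and third rows give the column $\lambda=1$.\qed

\section{Finding the cusp lattice}

Proposition \ref{bounds} says that $\Lambda$ has small covolume and many symmetries, while Corollary \ref{short} says that it has no short vectors. We now show that few lattices meet both demands.

Write $\omega=e^{2\pi i/3}$, $\xi=e^{\pi i/3}$ and $\mO=\BZ[\omega]$, and let $\mu_k$ be the group of $k$-th roots of unity. We call $\Lambda$ \emph{Eisenstein} if $\omega\Lambda=\Lambda$. In that case $E$ is integral exactly when the form $q=\frac{\sqrt3}{2}h$ takes values in $\mO$, and $d=\det q$. We call $\Lambda$ \emph{Gaussian} if $i\Lambda=\Lambda$. In that case $h$ takes values in $\BZ[i]$ and $d=\det h$.

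We need the Gaussian root lattice $D_4$, whose roots have $h=2$ and which has $d=2$. We also need the Eisenstein root lattices $E_6$ and $E_8$, whose roots have $q=3$ and which both have $d=9$. The automorphism groups of these three lattices are the Shephard--Todd groups $G_8$, $G_{26}$ and $G_{32}$, of orders $96$, $1296$ and $155520$. See \cite{cs} and \cite{lt} for these lattices and groups.

\begin{proposition}\label{cases}
Suppose that $\Vol(\CH^n/\Gamma)\le v_n$. Then, up to a rotation, one of the following holds.
\begin{itemize}
\item[(I)] $n=4$ or $5$, $\lambda=1$, $\Lambda=E_6$ or $E_8$ respectively, and $F=\Aut\Lambda$.
\item[(II)] $n=3$, $\lambda=\sqrt2$, $\Lambda=D_4$ and $F=\Aut\Lambda$.
\item[(III)] $n=3$ or $4$, $3\le\lambda^2<\frac92$, and $\Lambda$ has an $\mO$-basis which is orthonormal for $q$. The index of $F$ in $\Aut\Lambda=\mu_6\wr S_m$ is $1$ if $n=3$, and at most $2$ if $n=4$.
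\end{itemize}
\end{proposition}

We first list the large finite groups.

\begin{lemma}\label{groups}
Let $F$ be a finite subgroup of $\U(m)$ which preserves a lattice of rank $2m$.
\begin{enumerate}
\item If $m=2$ and $|F|>48$, then either $F=G_8$, or $|F|=72$ and $\omega\in F$.
\item If $m=3$ and $|F|>432$, then either $F$ is one of $G_8\times\mu_6$, $G_{26}$, or $|F|=648$ and $\omega\in F$, or $F$ is a monomial group of order $1296$ containing $\mu_6^3$.
\item If $m=4$ and $|F|>60000$, then $F=G_{32}$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof:} Call a subspace \emph{rational} if it is spanned over $\BR$ by lattice vectors. The fixed space of a subgroup of $F$ is rational, and so is its orthogonal complement. The scalars in $F$ form a group of order $1$, $2$, $3$, $4$ or $6$. Twice the real part of every trace is an integer. All traces lie in $\mO$ if $\omega\in F$, and in $\BZ[i]$ if $i\in F$.

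An abelian subgroup $A$ splits $\BC^m$ into rational complex subspaces, on each of which it acts through a cyclic group. On a summand of dimension $1$, $2$, $3$ or $4$, the degree of the cyclotomic polynomial limits the order of this cyclic group to $6$, $12$, $18$ or $30$. Hence $|A|\le6^m$. If $m=2$ and $|A|>24$, or $m=3$ and $|A|>72$, then all the summands are lines.

\smallskip
\noindent\emph{Case 1: $F$ is not primitive.} For $m=2$, the group $F$ has an abelian subgroup $A$ of index at most $2$. So $|F|>48$ forces $A=\mu_6^2$ and $|F|=72$.

Let $m=3$ and $|F|>432$. If $F$ is reducible, then the fixed space of its commutator subgroup is a rational line. By (1), $F$ must then be all of $G_8\times\mu_6$. If $F$ is irreducible, then it is monomial, and its diagonal subgroup $A$ has order greater than $72$. The three diagonal characters of $A$ have the same order, which must be $6$. So $A$ has index at most $2$ in $\mu_6^3$, and $F$ is one of the last two types in (2).

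For $m=4$, we claim that a reducible group has order at most $96^2$. This follows from the bounds above if the group is abelian or has a proper invariant rational complex subspace. Otherwise it preserves two irreducible planes and acts faithfully on each. Its order is then at most $2\cdot6^4$ if it is imprimitive on one of the planes, and at most $60\cdot30$ if not. This proves the claim. An irreducible imprimitive group is monomial or has a reducible subgroup of index two, so its order is at most $24\cdot6^4=31104$.

\smallskip
\noindent\emph{Case 2: $F$ is primitive.} We use the classical lists of primitive subgroups of $\mathrm{PGL}(m,\BC)$; see \cite{bl}. The projective image of $F$ determines the commutator subgroup $[F,F]$. Suppose moreover that $F$ has the same projective image and the same scalars as $G_8$, $G_{26}$ or $G_{32}$. Then $F$ contains a scalar multiple of each reflection in that group. The condition on traces shows that the scalar lies in $F$, so $F$ is that group.

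For $m=2$ the image is $A_4$, $S_4$ or $A_5$. The last is excluded by the trace $(\sqrt5-1)/2$ in $[F,F]$. For $A_4$, an order greater than $48$ requires the scalars $\mu_6$. For $S_4$ there are traces of modulus $\sqrt2$, so $\omega\notin F$; the scalars must be $\mu_4$, and $F=G_8$.

For $m=3$ the image has order greater than $72$, hence order $168$, $216$ or $360$. In the first case $[F,F]$ has the trace $(-1+\sqrt{-7})/2$, so $|F|\le336$. In the last case it has the trace $\varphi$, which is impossible. In the middle case the image is that of $G_{26}$ and $\omega\in[F,F]$, so either $|F|=648$ or $F=G_{26}$.

For $m=4$ the image has order greater than $10000$. It is therefore the image of $G_{31}$, of order $11520$, or the image of $G_{32}$. In the first case $i\in[F,F]$, so $|F|=46080$, which is too small. In the second case $[F,F]$ contains $-1$ and has the trace $1+3\omega$. Since $|F|>51840$, the scalars are $\mu_6$ and $F=G_{32}$.\qed

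\begin{lemma}\label{lattices}
In the following statements $k$ and $l$ denote positive integers.
\begin{enumerate}
\item If $F=G_8$, then $\Lambda=\sqrt k\,D_4$ and $d=2k^2$.
\item If $F=G_{32}$, then $\Lambda=\sqrt k\,E_8$ and $d=9k^4$.
\item If $F=G_{26}$, then either $\Lambda=\sqrt k\,E_6$ and $d=9k^3$, or else $d=3k^3$ and $\Lambda$ has a vector with $q=2k$.
\item If $F=G_8\times\mu_6$, then $d=2k^2l$ and $\Lambda$ has a vector with $h=2l/\sqrt3$.
\item If $F$ is monomial of order $1296$ in $\U(3)$, then $d=k^3$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof:} In (1)--(3), take a reflection in $F$ of order $4$, $3$ and $3$ respectively, and a shortest vector of $\Lambda$ in its root line. The orbit of this vector spans a multiple $\Lambda_0$ of the root lattice, and $(1-r)\Lambda\subset\Lambda_0$ for every reflection $r$ conjugate to the chosen one.

Rescale $\Lambda_0$ to be the root lattice itself. The last condition then says that $\Lambda$ lies in $1+i$ times the Hermitian dual of $\Lambda_0$ in (1), and in $\sqrt{-3}$ times that dual in (2) and (3). Comparing determinants, this larger lattice contains $\Lambda_0$ with index $1$, $1$ and $3$ respectively. In the last case it is
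\[
\{x\in\mO^3:x_1+x_2+x_3\equiv0\bmod\sqrt{-3}\},
\]
which has determinant $3$ and minimum $2$. The integrality of $E$ now leaves only the stated scalings.

In (4) and (5), note that if $r$ is a reflection with eigenvalue $\xi$, then $r(1-r)$ is the orthogonal projection onto its root line. So $\Lambda$ splits off an Eisenstein lattice of rank one along each such line. In (5) these three summands are permuted transitively by $F$.\qed

\bigskip
\noindent\emph{Proof of Proposition \ref{cases}:} Let $h_0$ be the minimum of $h$ on $\Lambda-\{0\}$. The densest lattice packings in dimensions $4$, $6$ and $8$ are given by $D_4$, $E_6$ and $E_8$ and by no other lattices (see \cite{cs}). Thus
\begin{equation}\label{hermite}
d\ge\frac{h_0^2}{2},\qquad d\ge\frac{\sqrt3\,h_0^3}{8},\qquad d\ge\frac{h_0^4}{16}
\end{equation}
for $n=3$, $4$ and $5$ respectively. By Corollary \ref{short}(1), we have $h_0\ge2\sqrt3$ if $\lambda=1$, $h_0\ge2$ if $\lambda=\sqrt2$, and $h_0>\sqrt2$ if $\lambda=\varphi$.

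We will use the following observation several times. If $n\le4$ and $\Lambda$ is Eisenstein with $d\le2$, then by (\ref{hermite}) it has a vector with $q=1$, that is, with $h=2/\sqrt3$. Such a vector forces $\lambda\ge\sqrt3$. It also spans an orthogonal summand, so if $d=1$ then $\Lambda$ has an orthonormal basis.

\smallskip
\noindent\emph{Case 1: $n=3$.} If $\lambda=1$, then $d\ge6$ and $|F|>12d$. So $F=G_8$ and $d$ is $6$ or $7$, contrary to Lemma \ref{lattices}(1).

If $\lambda=\sqrt2$, then $d\ge2$ and $|F|>32d$. So $d=2$ and $|F|$ is $72$ or $96$. The observation excludes $72$, and we are in (II).

If $\lambda=\varphi$, then $d\ge2$ and $|F|>96$, which is impossible.

If $\lambda\ge\sqrt3$, then $R>59$. So $d=1$ and $|F|=72$. As $\lambda^3<72/K_3$, we are in (III).

\smallskip
\noindent\emph{Case 2: $n=4$.} If $\lambda=1$, then $d\ge9$ and $|F|>75d$. So $|F|=1296$ and $d\le17$. By Lemma \ref{lattices} we are in (I).

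If $\lambda=\sqrt2$, then $d\ge2$ and $|F|>258d$. If $F=G_8\times\mu_6$ or $|F|=648$, then $d=2$ and there is a vector with $h=2/\sqrt3$, a contradiction. So $|F|=1296$ and $d\le5$. By Lemma \ref{lattices}, $d=3$ and there is a vector $v$ with $q(v)=2$. Now $E(v,\omega v)=-2$, so Corollary \ref{short}(3) applies to $v$, $\omega v$ and $\omega^2v$. It gives $\frac12\le\frac13+\frac19$, which is false.

If $\lambda\ge\varphi$, then $|F|>442d$. Lemmas \ref{groups} and \ref{lattices} show that $\Lambda$ is Eisenstein, $d=1$ and $|F|\ge648$. As $\lambda^4<1296/K_4<(9/2)^2$, we are in (III).

\smallskip
\noindent\emph{Case 3: $n=5$.} If $\lambda=1$, then $d\ge9$ and $|F|>7700d$. So $F=G_{32}$ and $d\le20$, and we are in (I).

Suppose that $\lambda=\sqrt2$ and $d=1$. Then equality holds in (\ref{hermite}), so $(\Lambda,\re h)$ is the self-dual real lattice $E_8$. Since $E$ is integral, $i\Lambda$ lies in the dual lattice, and so $i\Lambda=\Lambda$. If $v$ is a root, then $iv$ is a root orthogonal to it. Given two orthogonal roots of $E_8$, there is a third root which has inner product $-1$ with the first and $0$ with the second. Corollary \ref{short}(3) now gives $\frac12\le\frac14+\frac19$, which is false.

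In every remaining case $|F|>67000$ and $R>34000$. But then $F=G_{32}$, and so $R\le17280$.\qed

\section{Closing up the quadrilaterals}

The lattices $\Lambda$ and $\Lambda'$ are isometric, but so far we know nothing about their relative position. In case (III) we do not yet know $\lambda$ either. The purpose of this section is to remove this freedom.

\begin{proposition}\label{rigid}
Fix $n$ and one of the cases of Proposition \ref{cases}. Then $\lambda$ is determined, and the pair $(N,N')$ is determined up to a rotation. In case (III), $\lambda=\sqrt3$ and $\tau(v)=\tau'(v)=q(v)/2$ on $\Lambda=\Lambda'$. In cases (I) and (III), $\Gamma_0$ lies in an arithmetic lattice.
\end{proposition}

\noindent\emph{Proof:} Note that $N$ is determined by the values of $\tau$ on a generating set of $\Lambda$.

\smallskip
\noindent\emph{Case (I).} By Corollary \ref{short}(1), $\tau(v)=\frac12$ for every root $v$. This determines $N$. Since $\lambda=1$, the element $\sigma=T_{p_\infty}T_{p_0}T_{p_\infty}$ of $\Gamma_0$ is the map $(a,\zeta,b)\mapsto(ib,\zeta,ia)$, which exchanges the two horoballs. So $\iota N'\iota=\sigma N\sigma^{-1}$, which determines $N'$.

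On $\Lambda$ the form $\frac12h$ takes values in $i\mO$, and $\frac14h(v)+\frac i2=i\bar\xi$ for each root $v$. Hence $N$ and $\sigma$ preserve the $\mO$-lattice $i\mO\oplus\Lambda\oplus\mO$. The form $\sqrt3\langle\ ,\ \rangle$ takes values in $\mO$ on this lattice, so its automorphism group is arithmetic.

\smallskip
\noindent\emph{Case (II).} Again $\tau$ and $\tau'$ equal $\frac12$ on all roots. Fix a root $v'$ of $\Lambda'$, and for each root $v$ of $\Lambda$ put $s(v)=\frac12e^{-\pi i/4}h(v,v')$. Then $|s(v)|\le1$. Lemma \ref{quad}, with $z=\bar z'=(1+i)/2$, gives $Q=\sqrt2\,|1-s(v)|$. Thus
\begin{equation}\label{alt}
s(v)=1\qquad\text{or}\qquad|1-s(v)|^2\ge\tfrac12.
\end{equation}

Every direction in $\BR^4$ is within $\pi/4$ of a root of $D_4$. So we may choose $v$ such that $s=s(v)=a+ib$ has $a\ge1/\sqrt2$. We claim that $s=1$.

If not, then (\ref{alt}) gives $1\ge a^2+b^2\ge2a-\frac12$. Therefore
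\[
a\le0.75,\qquad0.64<|b|<0.71,\qquad1-|s|^2<0.086.
\]
Let $\kappa=(1\pm i)/2$, with the sign chosen so that $\re(\kappa s)=(a+|b|)/2$. Then $|\kappa s|\le1/\sqrt2$, $\re(\kappa s)>0.673$ and $|\im(\kappa s)|<0.055$. Hence $0.29<|1-\kappa s|<0.34$.

The lattice $D_4$ has a root $v_1=\kappa v+w$ with $h(w,v)=0$ and $h(w)=1$. By the Cauchy--Schwarz inequality in the orthogonal complement of $v$,
\[
|s(v_1)-\kappa s|\le\sqrt{(1-|s|^2)/2}<0.21.
\]
So $0<|1-s(v_1)|<0.55$, which contradicts (\ref{alt}).

This proves the claim, which says that $e^{\pi i/4}v'$ is a root of $\Lambda$. Since $v'$ was arbitrary, $\Lambda'=e^{-\pi i/4}\Lambda$.

\smallskip
\noindent\emph{Case (III).} We use coordinates with respect to a $q$-orthonormal basis $b_1,\dots,b_m$ of $\Lambda$. Let $f=\diag(\xi,\bar\xi)$ if $m=2$, and $f=\diag(\xi,\bar\xi,1)$ if $m=3$. Then $f$ and its cyclic permutations lie in $[F,F]$. This is clear for $m=2$. For $m=3$, any subgroup of index at most two in $\mu_6\wr S_3$ contains the cyclic permutation of the coordinates, $\diag(\omega,1,1)$ and $\diag(-1,-1,1)$. The commutators of the first with the other two, and their conjugates, generate a group containing $f$.

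We first show that $\tau=q/2$. Since $2\re q\equiv E$ modulo $2$ on $\Lambda$, equation (\ref{law}) shows that $\tau-q/2$ is a homomorphism $\Lambda\to\BR/\BZ$. If $q(v)=1$, then by Corollary \ref{short}(1) every element of $\tau(v)$ has square greater than $\frac29-\frac1{12}$. So $\tau(v)$ is within $0.13$ of $\frac12$. Applying this to the vectors $b_j$ and $\omega b_j$, we can write
\[
\tau(v)=\tfrac12q(v)+E(x,v),\qquad x_j=\alpha_j+\beta_j\omega,
\]
with $\alpha_j$ and $\beta_j$ real and of modulus less than $0.13$. Thus $|x_j|^2<0.06$.

Temporarily conjugate $\Gamma$ by $T(x,0)$. By (\ref{law}) this replaces $\tau$ by $q/2$, and it moves the center of $p_0$ to $y=(x,0)$. Write an element of $\Gamma_\infty$ as $T(w,t)g$ with $g\in F$. It normalizes $N$, and so does the rotation $g$. Therefore $E(w,\Lambda)\subset\BZ$, and as $d=1$ this means that $w\in\Lambda$. So every $g\in F$ has a lift to $\Gamma_\infty$ which is the product of $g$ and a vertical translation. Taking commutators, we see that the rotation $f$ itself lies in $\Gamma_\infty$. Now
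\[
|z(fy,y)|=\tfrac12|h(x-fx,x)|\le\frac{|x_1|^2+|x_2|^2}{\sqrt3}<\frac1\lambda.
\]
By Lemma \ref{triple}, $f$ fixes $y$, so $x_1=x_2=0$. When $m=3$, a cyclic permutation of $f$ gives $x_3=0$ as well. Hence $x=0$, and the conjugation was trivial. We have shown that $\tau=q/2$ and $f\in\Gamma$. The same argument applied to $\iota\Gamma\iota$ gives $\tau'=q/2$.

The rotation $f$ commutes with $\iota$, so it preserves $\Lambda'$. It is therefore monomial in a $q$-orthonormal basis of $\Lambda'$. A non-diagonal monomial matrix of size at most three has trace zero or has two opposite eigenvalues, and $f$ has neither property. Since the eigenvalues of $f$ are distinct, $\Lambda'$ has a $q$-orthonormal basis $b'_1,\dots,b'_m$ with $b'_j\in\BC b_j$.

Finally, put $s=\lambda/\sqrt3$, so that $1\le s^2<\frac32$. We apply Lemma \ref{quad} with $v\in\mu_6b_j$, $v'=b'_j$ and $z=\bar z'=\xi/\sqrt3$. This gives
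\[
Q=|1+s^2\omega-s\,q(v,v')|,\qquad|q(v,v')|=1.
\]
Let $A=|1+s^2\omega|$. Then $A^2=s^2+(s^2-1)^2$, so $A^2<\frac74$ and $0\le A-s<\frac18$. For one of the six choices of $v$, the arguments of $q(v,v')$ and $1+s^2\omega$ differ by at most $\pi/6$. For that choice,
\[
Q^2\le(A-s)^2+(2-\sqrt3)As<\tfrac12.
\]
Therefore $Q=0$. It follows that $A=s$, so $s=1$ and $q(v,v')=1+\omega\in\mu_6$. Thus $\lambda=\sqrt3$ and $\Lambda'=\Lambda$.

Now $N=N'$, and both $N$ and $\iota$ preserve the $\mO$-lattice
\begin{equation}\label{L}
L=\tfrac1{\sqrt3}\mO\oplus\Lambda\oplus\mO.
\end{equation}
The form $\sqrt3\langle\ ,\ \rangle$ is integral and unimodular on $L$, so $\Gamma_0$ lies in an arithmetic lattice.\qed

\section{Fullness of the pair}

The covering argument of this section is of the kind used by Allcock (\cite{al}), following Conway, to show that complex reflection groups have finite covolume.

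\begin{proposition}\label{full}
If $\Vol(\CH^n/\Gamma)\le v_n$, then the pair $(p_\infty,p_0)$ is full.
\end{proposition}

\noindent\emph{Proof:} By symmetry it is enough to consider $N$. Given $y=(\zeta,t)$, let $v$ be a point of $\Lambda$ nearest to $\zeta$. There is some $\gamma\in N$ lying over $v$ with $|\im z(y,\gamma0)|\le\frac12$, and then
\[
|z(y,\gamma0)|^2\le\tfrac1{16}h(\zeta-v)^2+\tfrac14.
\]
The squared covering radii of $A_2$, $D_4$, $E_6$ and $E_8$ are $\frac13$, $\frac12$, $\frac23$ and $\frac12$ times their minimal norms (\cite{cs}). So the right-hand side is at most $\frac7{12}<1$ in case (I), and at most $\frac5{16}<\frac12$ in case (II). In case (III) it is at most $\frac{m^2}{108}+\frac14\le\frac13=\lambda^{-2}$.

It remains to consider equality in case (III). This requires that $m=3$, that every coordinate of $\zeta$ is a deep hole of $\mO$, and that $\im z(y,\gamma0)=\pm\frac12$. After applying an element of $N$ and multiplying $b_1$ by a unit, we may assume that $v=0$ and $\zeta_1=\frac12+\frac{i}{2\sqrt3}$. Then $b_1$ is another nearest point. Using it instead changes $\im z$ by $-\tau(b_1)-\frac12E(\zeta,b_1)=-\frac23$ modulo $1$, and the inequality becomes strict.\qed

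\begin{proposition}\label{closing}
If the pair $(p_\infty,p_0)$ is full, then $\Gamma_0$ is a lattice, each of its cusps is equivalent to $p_\infty$ or $p_0$, and $\mB=\Gamma_0p_\infty\cup\Gamma_0p_0$.
\end{proposition}

\noindent\emph{Proof:} Let $\mB_0=\Gamma_0p_\infty\cup\Gamma_0p_0$. Since $\mH/N$ is compact, there is an $\epsilon>0$ such that every $y$ satisfies $|z(y,\gamma0)|\le1/\lambda-\epsilon$ for some $\gamma\in N$. By (\ref{height}), a point with $u<\epsilon$ then has greater height relative to some $\gamma p_0$ than relative to $p_\infty$. The same holds with $p_\infty$ and $p_0$ exchanged.

Given $X\in\CH^n$, choose $p\in\mB_0$ which maximizes $u_p(X)$. By the previous paragraph, $u_p(X)\ge\epsilon$. So $\CH^n/\Gamma_0$ is covered by the images of $\{u\ge\epsilon\}/N$ and of the corresponding set at $p_0$. Each of these is the union of a compact set and a cusp neighborhood. This proves the first two assertions.

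If some $p\in\mB$ were not in $\mB_0$, then a point with $u_p>1/(\lambda^2\epsilon)$ would have height less than $\epsilon$ relative to every element of $\mB_0$. We have just seen that this is impossible.\qed

\section{Proof of the main theorem, and further questions}

We need the volumes of three known orbifolds. Let $\mu=(\mu_1,\dots,\mu_{n+3})$ be weights in $(0,1)$ with sum $2$, and let $\Sigma$ be the symmetric group on a set of indices of equal weight. Suppose that whenever $i\ne j$ and $\mu_i+\mu_j<1$, the number $(1-\mu_i-\mu_j)^{-1}$ is an integer, or half an integer if both indices lie in that set. Deligne and Mostow (\cite{dm}, \cite{mo}) proved that the completion of $\mathcal{M}_{0,n+3}/\Sigma$ is then a complex hyperbolic orbifold. It is non-compact if some of the weights sum to $1$. By McMullen's formula (\cite{mc}), its volume is $(-4\pi)^n\chi/(n+1)!$, where
\[
|\Sigma|\,\chi=\sum_{P}(-1)^{|P|+1}(|P|-3)!\prod_{B\in P}\max\Big(0,\ 1-\sum_{i\in B}\mu_i\Big)^{|B|-1}.
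\]
Here $P$ runs over the partitions of the indices into at least three blocks. Grouping the terms by $|P|$, we obtain the following.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c|c|c}
$\mu$ & $\Sigma$ & $|\Sigma|\,\chi$ & $\chi$\\
\hline
$\frac14(1^5,3)$ & $S_5$ & $-6+10-\frac{35}{8}+\frac5{16}$ & $-\frac1{1920}$\\
$\frac13(1^6)$ & $S_6$ & $-6+10-5+\frac59$ & $-\frac1{1620}$\\
$\frac16(1^7,5)$ & $S_7$ & $-120+336-\frac{665}{2}+\frac{3640}{27}-\frac{8057}{432}+\frac{217}{648}$ & $-\frac1{6531840}$
\end{tabular}
\end{center}
The first and third orbifolds have volumes $v_3$ and $v_5$. Their groups are defined over $\BZ[i]$ and $\mO$, so they are arithmetic. The group of the second is the projective automorphism group of the unimodular Eisenstein lattice of signature $(3,1)$; see \cite{act}.

\bigskip
\noindent\emph{Proof of Theorem \ref{main}:} Suppose that $\Vol(\CH^n/\Gamma)\le v_n$. Then $\Gamma$ falls under one of the cases of Proposition \ref{cases}. By Propositions \ref{rigid}, \ref{full} and \ref{closing}, the subgroup $\Gamma_0$ is a lattice, and the case determines $N$, $\Gamma_0$ and $\mB$ up to a rotation.

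Let $n=4$. In both case (I) and case (III), $\Gamma_0$ has finite index in $\Gamma$ and in an arithmetic lattice. So $\Gamma$ is arithmetic. Emery and Stover (\cite{es}) proved that the least Euler characteristic of a non-cocompact arithmetic lattice in $\PU(4,1)$ is
\[
\tfrac5{16}\,\zeta(-1)\,L(-2)\,\zeta(-3)\,L(-4)=\tfrac5{16}\cdot\tfrac1{12}\cdot\tfrac29\cdot\tfrac1{120}\cdot\tfrac23=\tfrac1{31104},
\]
and that exactly two isomorphism classes attain it. In this formula $\zeta$ is Riemann's function and $L$ is the Dirichlet $L$-function of $\BQ(\sqrt{-3})$. By Mostow--Prasad rigidity, this proves the theorem for $n=4$.

Next we exclude case (III) for $n=3$. Let $G$ be the projective automorphism group of the lattice (\ref{L}). Up to the sign of the form, this lattice is the unique unimodular Eisenstein lattice of signature $(3,1)$. So $\chi(G)=-1/1620$. The group $G$ contains $\Gamma_0$ and $\iota$, so $Gp_\infty\supset\mB$. By Proposition \ref{closing} every cusp of $G$ is already the center of a horoball in $\mB$, and hence $Gp_\infty=\mB$. The translations in $G$ form the group $N$, and $G_\infty/N=\Aut\Lambda=F$. By (\ref{ford}), $\Gamma$ and $G$ have the same covolume, which is greater than $v_3$. This is a contradiction.

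So for $n=3$ only case (II) occurs, and for $n=5$ only case (I) occurs. In each of them $\mB$, $N$ and $|F|$ are determined, and by (\ref{ford}) so is the volume. In other words, all non-cocompact lattices of covolume at most $v_n$ have the same covolume. The examples above show that this common value is $v_n$.

For uniqueness, let $G$ be the stabilizer of $\mB$ in $\PU(n,1)$. Its identity component fixes every horoball of $\mB$, so $G$ is discrete. Thus $G$ is a non-cocompact lattice containing $\Gamma$. Since $\Gamma$ has the least possible covolume, $\Gamma=G$. So $\Gamma$ is determined by $\mB$.\qed

\bigskip
\noindent\emph{Proof of Corollary \ref{hurwitz}:} Apply Theorem \ref{main} to the quotient of $M$ by its group of holomorphic automorphisms. Equality holds whenever $\pi_1(M)$ is a torsion-free normal subgroup of finite index in a minimizing lattice. By Selberg's lemma and residual finiteness, there are such subgroups of arbitrarily large index.\qed

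\bigskip
Lemmas \ref{inflate} and \ref{gap} hold in every dimension, and it is natural to try to continue up to $n=9$, where Emery and Stover locate the smallest cusped arithmetic orbifold of any dimension. Two difficulties appear. From $n=6$ onward, the bound on $R$ admits many more groups $F$, among them reducible groups and subgroups of large index in $\mu_6\wr S_m$. Also, for $\Lambda=\mO^m$ the bound admits values of $\lambda$ so large that no quadrilateral in Section 6 is forced to close. One would then need longer chains of horoballs, much as the estimates of \cite{gmm} need Mom-$3$ structures in addition to Mom-$2$ structures. We have not carried this out.

\end{document}
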